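# The arithmetic Siegel–Weil formula for GSpin Shimura varieties at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local arithmetic Siegel–Weil formula for GSpin Rapoport–Zink spaces of hyperspecial level over $\mathbb Q_2$, in every dimension. It was known in all dimensions only in odd residue characteristic. We deduce Kudla's formula for every positive definite Fourier coefficient for even unimodular lattices of signature $(m-2,2)$, with no prime excluded. The proof extends Terstiege's difference divisors to cycles of dimension one. It works for all primes.

## 1. Introduction

### 1.1. Results

Let $p$ be any prime, $F=\mathbb Q_p$, $O=\mathbb Z_p$, $k=\overline{\mathbb F}_p$, $\breve O=W(k)$ and $\breve F=\breve O[1/p]$. For a quadratic form $Q$, put $(x,y)=Q(x+y)-Q(x)-Q(y)$. Lattices are always nondegenerate. A lattice $H$ is *integral* if $Q(H)\subset O$, and *self-dual* if moreover $H=H^\vee$. It is *hyperspecial* if it is self-dual, or if $p=2$ and it is integral of odd rank with $[H^\vee:H]=2$.

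Let $H$ be hyperspecial of rank $m=n+1\ge3$. Let $\mathrm{RZ}$ be the basic Rapoport–Zink space of $G=\mathrm{GSpin}(H)$, and put $\mathcal N=p^{\mathbb Z}\backslash\mathrm{RZ}$. The space $\mathbb V$ of special quasi-endomorphisms has the same dimension and discriminant as $H_F$ and the opposite Hasse invariant. For $L\subset\mathbb V$, let $\mathcal Z(L)$ be the locus where all elements of $L$ are endomorphisms. For a lattice $L\subset \mathbb V$ with basis $x_1,\dots,x_n$, put
$$\mathrm{Int}(L)=\tfrac12\,\chi\big(\mathcal N,\ \mathcal O_{\mathcal Z(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{\mathcal Z(x_n)}\big).$$
The factor $\frac12$ appears because $\mathcal N$ consists of two copies of the space used in [LZ2].

Let $H_j$ be the orthogonal sum of $H$ and $j$ hyperbolic planes. The density polynomial $\alpha(X,L)$ of a lattice with basis $x_1,\dots,x_r$ is defined by
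$$\alpha(p^{-j},L)=\lim_{N\to\infty}\frac{\#\{y\in(H_j/p^N)^r:\ Q(y_a)\equiv Q(x_a),\ (y_a,y_b)\equiv(x_a,x_b)\}}{p^{N(r(m+2j)-r(r+1)/2)}}.$$
A nondegenerate space of dimension $n$ cannot embed in both $H_F$ and $\mathbb V$, because the discriminant determines its orthogonal complement. So $\alpha(1,L)=0$ for $L\subset\mathbb V$ of rank $n$. Put
$$\partial\mathrm{Den}(L)=-\frac{\alpha'(1,L)}{c(H)},\qquad c(H)=p^{-m(m-1)/2}\,|\mathrm{SO}(H)(\mathbb F_p)|.$$

**Theorem A.** *For every prime $p$, including $p=2$, every hyperspecial $H$ of rank $n+1\geq 3$, and every lattice $L\subset\mathbb V$ of rank $n$,*
$$\mathrm{Int}(L)=\partial\mathrm{Den}(L).$$

Now let $\Lambda$ be an even unimodular $\mathbb Z$-lattice of signature $(m-2,2)$. Its GSpin Shimura stack is smooth over $\mathbb Z$. For a positive definite half-integral matrix $T$ of size $n=m-1$, let $Z(T)$ be the special cycle. Put
$$\widehat{\deg}\,Z(T)=\sum_p\chi\big(Z(T)_p,\ \mathcal O_{Z(t_{11})}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{Z(t_{nn})}\big)\log p,$$
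where $Z(T)_p$ is the part supported over $p$. Here $\chi$ is computed at neat level and divided by the degree of the cover. Let $\alpha_p(X,T)$ be the density polynomial for $H=\Lambda_p$.

**Theorem B.** *For every such $T$,*
$$\widehat{\deg}\,Z(T)=\zeta(m/2)\prod_{i=1}^{m/2-1}\zeta(2i)\cdot\frac{d}{ds}\Big|_{s=0}\prod_p\alpha_p(p^{-s},T).$$
*Equivalently, $\widehat{\deg}\,Z(T)\,q^T=C_m\,E'_T(\tau,0)$. Here $E(\tau,s)$ is the level one Siegel Eisenstein series of genus $n$ and weight $m/2$, and $C_m\neq0$ depends only on $m$.*

### 1.2. Previous results

These formulas belong to Kudla's conjectures [Ku].

- Gross and Keating [GK] computed the intersection numbers for the split lattice of rank 4 at every prime. This gives Theorem A for that lattice and for rank 3; see [ARGOS, KRY].
- For odd $p$, Terstiege [T2] treated the nonsplit lattice of rank 4, and Bruinier and Yang [BY] treated zero-dimensional intersections.
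- Li and Zhang [LZ2] proved Theorem A for all ranks and **odd $p$**. They name the place 2 as an obstacle to a global formula.
- Still for odd $p$, He, Zhang and Zhu [HZZ] treated almost self-dual level, and X. Li [Li] treated all finite extensions of $\mathbb Q_p$. The latter paper, from October 2026, lists $p=2$ as a remaining difficulty.
- The nonsingular coefficients that are not positive definite are archimedean. They were treated in [BY, GS].

To my knowledge, Theorem A is new at $p=2$ for all $m\ge5$ and for the nonsplit lattice of rank 4. Theorem B is new for $m>4$ whenever the prime 2 contributes. We do not treat singular coefficients or proper extensions of $\mathbb Q_2$.

### 1.3. Method

Terstiege [T1] replaces a special divisor by the difference $\mathcal Z(x)-\mathcal Z(x/p)$, and separates the horizontal and vertical parts of the resulting intersections. We take such differences in rank $n-1$.

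Let $U\subset\mathbb V$ be nondegenerate of dimension $n-1$. For a function $M\mapsto f_M$ on the lattices of $U$ that vanishes on non-integral lattices, put
$$f^\circ_M=\sum_{M\subset M'\subset p^{-1}M}(-1)^ip^{i(i-1)/2}f_{M'},\qquad i=\operatorname{length}(M'/M).$$
Möbius inversion gives the finite sum
$$f_M=\sum_{M'\supset M}f^\circ_{M'}.\tag{1}$$
We apply this to $\mathrm{Int}_M(x)=\mathrm{Int}(M+Ox)$ and $\partial\mathrm{Den}_M(x)=\partial\mathrm{Den}(M+Ox)$.

Call $M$ *horizontal* if it embeds isometrically in $H$ as a direct summand. For horizontal $M$, the two differences agree by Gross–Keating. For every other $M$, we show that both are Whittaker functions of $\mathrm{SL}_2(O)$-invariant vectors. A uniqueness theorem then finishes the proof. We need neither explicit 2-adic densities in higher rank nor the Bruhat–Tits stratification.

The Fourier invariance of vertical curves, the use of an uncertainty principle, and the reduction of horizontal terms to Gross–Keating are ideas of Li and Zhang [LZ1, LZ2]. Deriving local identities from global modularity follows [Zh, Luo, Li]. Primitive decompositions of densities were used in this subject in [CY, HLSY].

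## 2. Results used

The following results hold for all $p$, including 2.

**(F1) The Rapoport–Zink space.** The formal scheme $\mathrm{RZ}$ is formally smooth and locally formally of finite type over $\breve O$, of relative dimension $m-2$. It is functorial in the group and carries an action of $J=\mathrm{GSpin}(\mathbb V)$. If $\mu$ is the Hodge cocharacter and $b$ is the basic element, then $\mathbb V=(H_{\breve F})^{b\sigma=1}$ and
$$\mathrm{RZ}(k)=\{g\in G(\breve F)/G(\breve O):\ g^{-1}b\sigma(g)\in G(\breve O)\mu(p)G(\breve O)\}.$$
The point $g$ lies on $\mathcal Z(x)$ if and only if $x\in gH_{\breve O}$.

Moreover, $\mathrm{RZ}$ is a closed formal subscheme of the Rapoport–Zink space of the $p$-divisible group attached to $b$ and the Clifford algebra $C(H)$. Its irreducible components are proper.

Representability is [PR, Theorem 4.10.6], completed by [GLX]. The closed immersion is checked on perfected reduced loci and on the completed local rings described in [KMP]. Properness is [RZ, Proposition 2.32].

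*From now on, $H$ is self-dual of even rank $m\ge4$, unless stated otherwise.*

**(F2) Deformation theory** ([AGHM, §4.3]; see also [HM, §5]). Let $\omega$ be the isotropic Hodge line bundle, and let $I_x$ be the ideal of $\mathcal Z(x)$. The Grothendieck–Messing obstruction to lifting $x$ is a surjection $\omega|_{\mathcal Z(x)}\to I_x/I_x^2$.

The tangent space of the special fibre at $z$ is $\operatorname{Hom}(\omega_z,\omega_z^\perp/\omega_z)$. If $z\in\mathcal Z(x)$, the de Rham realization of $x$ lies in $\omega_z^\perp$. The tangent vectors to $\mathcal Z(x)$ are the maps with image orthogonal to it.

Choose a rational quadratic space $V$ of signature $(m-2,2)$ with $V_p=H_F$. We also write $G$ for $\mathrm{GSpin}(V)$. For neat $K^p$, let $\mathcal M$ be the smooth integral model over $\breve O$ of level $G(O)K^p$ [KMP].

Let $A$ be the Kuga–Satake abelian scheme, up to prime-to-$p$ isogeny. It has dimension $2^{m-1}$, a $\mathbb Z/2$-grading, and a right action of $C(V)$ by quasi-endomorphisms. Its rational $\ell$-adic Tate modules are $C(V_\ell)$, and in characteristic zero $T_pA\cong C(H)$. Special quasi-endomorphisms act on these by left multiplication by vectors.

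**(F3) Global special cycles** ([HM, §2]). Let $t>0$, and let $\mathcal U\subset V(\mathbb A_f^p)$ be compact open and $K^p$-stable. The scheme $Z(t,\mathcal U)$ of special endomorphisms of norm $t$ with realization in $\mathcal U$ is finite and unramified over $\mathcal M$. Étale locally it is a Cartier divisor. We define $Z(t,\phi^p)$ for Schwartz functions by linearity. The scheme of $r$-tuples with a fixed positive definite Gram matrix has generic fibre smooth of codimension $r$, or empty.

**(F4) Uniformization.** At a supersingular point, the special quasi-endomorphisms form a positive definite space $V'$ with $V'_p=\mathbb V$ and $V'_\ell=V_\ell$ for $\ell\ne p$ ([MP], and [KMP, Appendix] for $p=2$). The completion of $\mathcal M$ along the supersingular locus is
$$\mathrm{GSpin}(V')(\mathbb Q)\backslash\big(\mathrm{RZ}\times G(\mathbb A_f^p)/K^p\big).$$
Under the resulting map $\Theta:\mathrm{RZ}\times\{1\}\to\mathcal M$, the divisor $Z(t,\phi^p)$ pulls back to $\sum_{x\in V',\,Q(x)=t}\phi^p(x)\mathcal Z(x)$.

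This is the uniformization of an isogeny class in [PR, §4.10] and [GLX]. There is only one supersingular class, and its group is $\mathrm{GSpin}(V')$, for the following reason. By dimension, $\operatorname{End}^0(A_s)=C(V')\otimes C(V)^{\rm op}$ at each supersingular point $s$. By Skolem–Noether, an isometry between the spaces $V'$ of two such points is induced by a $C(V)$-linear quasi-isogeny, unique up to $\mathbb Q^\times$. This quasi-isogeny is even or odd. After composing with a special endomorphism if necessary, it is even, and then it preserves the defining tensors.

**(F5) Modularity** ([Bo], [HMP]; this is [HM, Theorem F] in codimension one). For a proper curve $C\to\mathcal M_k$, the series
$$g_C(\tau,\phi^p)=-\phi^p(0)\deg\omega|_C+\sum_{t>0}\deg\big(Z(t,\phi^p)|_C\big)\,q^t$$
is modular of weight $m/2$ for the Weil representation of $V$. Since $V$ has signature $(m-2,2)$ and $H$ is self-dual, this implies
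$$g_C(-1/\tau,\phi^p)=-(\tau/i)^{m/2}\,g_C(\tau,\widehat{\phi^p}).$$

**(F6) Gross–Keating** ([GK, Proposition 5.4]; see [ARGOS] and [Y] for complete proofs and the comparison with densities at $p=2$). Let $\mathbb Y/k$ be the formal group of dimension 1 and height 2. Let $L\subset(\operatorname{End}\mathbb Y,\mathrm{Nrd})$ have rank 3. In the deformation space $\operatorname{Spf}\breve O[[t,t']]$ of $(\mathbb Y,\mathbb Y)$, the locus where $L$ lifts to homomorphisms has length $\partial\mathrm{Den}(L)$. The density is taken with respect to $H^{\rm GK}=(M_2(O),\det)$.

## 3. First properties and cancellation

Every lattice $M\subset\mathbb V$ of rank $r\le n$ has an $\mathrm{SO}(\mathbb V)$-translate with a basis $x_1,\dots,x_r$ in $V'$. Indeed, the orbit of a basis under $\mathrm{SO}(\mathbb V)\times\mathrm{GL}_r(O)$ is open in $\mathbb V^r$, and $V'$ is dense in $\mathbb V$.

**Construction 3.1.** Given such a basis, choose an integral lattice $\Lambda^p\subset V(\mathbb A_f^p)$ and an integer $N$ prime to $p$ with $N^2>4Q(x_i)$ for all $i$. Choose a neat $K^p$ stabilizing each $\mathcal U_i=x_i+N\Lambda^p$. Put $D_i=Z(Q(x_i),\mathcal U_i)$.

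If $y,y'$ are points of $D_i$ over one geometric point of $\mathcal M$, then $Q((y-y')/N)$ is a nonnegative integer less than 1. Thus $y=y'$. Hence $D_i$ is an effective Cartier divisor embedded in $\mathcal M$, and $\Theta^{-1}(D_i)$ is a disjoint union of cycles $\mathcal Z(y)$.

Put $Y=D_1\cap\dots\cap D_r$. Let $\Gamma$ be the stabilizer of $(x_1,\dots,x_r)$ in $\mathrm{GSpin}(V')(\mathbb Q)\cap K^p$. By (F4), the quotient by $\Gamma$ of $\mathcal Z(M)\subset\mathrm{RZ}$ is open and closed in the completion of $Y$ along its supersingular locus.

The map $\Theta$ factors through $\mathcal N'=(\mathbb Q^\times\cap K^p)\backslash\mathrm{RZ}$. This is a disjoint union of finitely many copies of $\mathcal N$, since $p$ shifts the valuation of the spinor similitude by 2.

**Lemma 3.2.** *Let $L\subset\mathbb V$ have rank $n$.*

1. *$\mathcal Z(L)\subset\mathcal N$ is a proper scheme killed by a power of $p$. It is empty if $L$ is not integral.*
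2. *For $x\ne0$, $\mathcal Z(x)$ is a Cartier divisor and $I_x/I_x^2\cong\omega|_{\mathcal Z(x)}$.*
3. *$\mathrm{Int}(L)$ depends only on the isometry class of $L$.*

*Proof.* (1) Use Construction 3.1 with $r=n$. The generic fibre of $Y$ is empty by (F3). At a point of $Y$, the self-dual rank $m$ isocrystal attached to $V$ has slope 0 with multiplicity at least $m-1$. So all its slopes are 0 and the point is supersingular. The supersingular locus is proper by (F1) and (F4), which gives the first assertion. The second follows from $x\circ x=Q(x)$.

(2) By (F2), $I_x$ is locally principal. If it is zero at some point, it is zero on a connected component of the regular formal scheme $\mathrm{RZ}$. The vectors $y$ for which $\mathcal Z(y)$ contains this component form a nonzero $O$-module stable under an open subgroup of $J$. They therefore span $\mathbb V$, contradicting (1). So $I_x$ is invertible, and the surjection in (F2) is an isomorphism.

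(3) We combine ideas of [T1, §3.1] and [Ho]. For independent $x,y$, let $D$ be the greatest common divisor of $\mathcal Z(x)$ and $\mathcal Z(y)$. Its ideal $I_D$ is the reflexive hull of $I_x+I_y$. The two Tor sheaves of $\mathcal O_{\mathcal Z(x)}$ and $\mathcal O_{\mathcal Z(y)}$ are
$$\mathcal O/(I_x+I_y)\qquad\text{and}\qquad (I_x\cap I_y)/I_xI_y\cong(\omega^2\otimes I_D^{-1})|_D.$$
Both depend only on $Ox+Oy$. So $\mathrm{Int}$ is unchanged by elementary operations on a basis. Finally, isometric lattices of rank $n$ are conjugate under $\mathrm{SO}(\mathbb V)$, which is the image of $J$. ∎

**Lemma 3.3 (cancellation).** *Let $P\subset H$ be either self-dual of even rank, or spanned by one vector of unit norm. Suppose that $H^\flat=P^\perp$ has rank $m^\flat\ge3$, and mark its associated objects with $\flat$. Then $\mathbb V=P_F\perp\mathbb V^\flat$. For $L^\flat\subset\mathbb V^\flat$ of rank $m^\flat-1$,*
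$$\mathrm{Int}(P\perp L^\flat)=\mathrm{Int}^\flat(L^\flat),\qquad \partial\mathrm{Den}(P\perp L^\flat)=\partial\mathrm{Den}^\flat(L^\flat).$$

When $p=2$ and $P$ has rank one, $H$ is strictly larger than $P\perp H^\flat$. The proof allows this.

*Proof.* The lattice $H^\flat$ is hyperspecial, and $G^\flat$ is the pointwise stabilizer of $P$. Choosing $b$ and $\mu$ in $G^\flat$ gives the decomposition of $\mathbb V$.

The algebra $C(H)$ is free as a left $C(H^\flat)$-module, and left multiplication by $P$ commutes with $G^\flat$. So (F1) gives a closed immersion $\mathcal N^\flat\to\mathcal Z(P)$. It pulls $\mathcal Z(x)$ back to $\mathcal Z^\flat(x)$ for $x\in\mathbb V^\flat$.

This map is surjective on points. If $P\subset gH_{\breve O}$, Witt's theorem over local rings gives $g\in G^\flat(\breve F)G(\breve O)$. The Cartan decomposition gives
$$G^\flat(\breve F)\cap G(\breve O)\mu(p)G(\breve O)=G^\flat(\breve O)\mu(p)G^\flat(\breve O).$$

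The radical of the bilinear form on $P\otimes k$ contains no nonzero vector with $Q=0$. Hence $P\otimes k$ injects into $\omega_z^\perp/\omega_z$ at each $z\in\mathcal Z(P)$. By (F2), the divisors given by a basis of $P$ meet transversally, and $\mathcal Z(P)$ is formally smooth of the same dimension as $\mathcal N^\flat$. Thus $\mathcal N^\flat=\mathcal Z(P)$.

The argument of Lemma 3.2(2) shows that the $\mathcal Z^\flat(x)$ are Cartier divisors. The projection formula now shows that $\mathrm{Int}^\flat$ is well defined and gives the first equality.

For the second, all embeddings $P\to H_j$ are conjugate. Pairing with $P$ is a surjection $H_j\to\operatorname{Hom}(P,O)$ with kernel $H^\flat_j$. Counting solutions gives
$$\alpha(X,P\perp L^\flat)=\alpha(X,P)\,\alpha^\flat(X,L^\flat).$$
The scheme of embeddings $P\to H$ is the smooth scheme $\mathrm{SO}(H)/\mathrm{SO}(H^\flat)$. So $\alpha(1,P)=c(H)/c(H^\flat)$ by Lang's theorem. Now differentiate at $X=1$, using $\alpha^\flat(1,L^\flat)=0$. ∎

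A hyperspecial lattice of odd rank has the form $P_0\perp\langle u\rangle$, with $P_0$ self-dual of even rank and $u$ a unit. It is the complement of a vector of norm $-u$ in the sum of $P_0$ and a hyperbolic plane. We may also add hyperbolic planes. By Lemma 3.3, **it suffices to prove Theorem A for $H$ self-dual of even rank $m\ge6$.** We assume this through §7.

**Proposition 3.4.** *If $M$ is horizontal, then $\mathrm{Int}^\circ_M=\partial\mathrm{Den}^\circ_M$.*

*Proof.* First, Theorem A holds for $H^{\rm GK}$. For that lattice, $G=\mathrm{GL}_2\times_{\mathbb G_m}\mathrm{GL}_2$, and the Clifford algebra is four copies of the sum of the two standard representations. So the universal $p$-divisible group is $(\mathcal Y\times \mathcal Y')^4$, with $\mathcal Y,\mathcal Y'$ formal of dimension 1 and height 2.

Over $k$, such a group with a quasi-isogeny to $\mathbb Y$ is determined by the height of the quasi-isogeny. Thus $\mathcal N$ has two points. At each, the closed immersion into $\operatorname{Spf}\breve O[[t,t']]$ is an isomorphism by dimension. A special endomorphism is a homomorphism $\mathcal Y\to \mathcal Y'$ together with its dual. Hence (F6) applies.

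Now embed $M$ in $H$ as a direct summand. The orthogonal complement $R$ of $M/pM$ in $H/pH$ has dimension 2. Every quadratic space of dimension 2, even a degenerate one, embeds in the split space of dimension 4. That space embeds in $H/pH$ because $m\ge6$. By Witt's theorem, which holds for quadratic forms in characteristic 2, $R$ lies in a split nondegenerate subspace $S\subset H/pH$ of dimension 4.

Lift a basis of $S^\perp\subset M/pM$ to $M$. The lifts span a self-dual lattice $P\subset M$ with $H\cong P\perp H^{\rm GK}$.

Every integral lattice $M'+Ox$ with $M'\supset M$ has $P$ as an orthogonal summand. By Lemmas 3.2 and 3.3 and the case of $H^{\rm GK}$, Theorem A holds for it. Both sides vanish for non-integral lattices. Taking differences proves the proposition. ∎

## 4. A uniqueness theorem

Fix an additive character $\psi$ of $F$ with conductor $O$. In $\mathrm{SL}_2(F)$, write $\mathbf n(b)$ for the upper unipotent elements, $\mathbf m(a)=\mathrm{diag}(a,a^{-1})$, and $w$ for the Weyl element. For a nondegenerate quadratic space $B$ of even dimension, the Weil representation on the Schwartz space $\mathcal S(B)$ is given by
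$$r_B(\mathbf n(b))\phi=\psi(bQ)\phi,\qquad r_B(\mathbf m(a))\phi(x)=\chi_B(a)|a|^{\dim B/2}\phi(ax),\qquad r_B(w)\phi=\gamma_B\hat\phi.$$
Measures are self-dual. The function $1_{H_j}$ is $\mathrm{SL}_2(O)$-invariant. We have $\gamma_{H_j}=1$ and $\gamma_{\mathbb V}=-1$, and the character $\chi_{\mathbb V}=\chi_{H_j}$ is unramified.

Let $U\subset\mathbb V$ be nondegenerate of dimension $n-1$, and let $E=U^\perp$, a plane. Then $\chi_U=\chi_E$ on $O^\times$. Let $I(s)$ be the space of smooth functions on $\mathrm{SL}_2(F)$ satisfying
$$f(\mathbf n(b)\mathbf m(a)g)=\chi_E(a)|a|^{s+1}f(g).$$
For $t\ne0$, put
$$W_t(f)=\lim_{N\to\infty}\int_{p^{-N}O}f(w\mathbf n(b))\,\psi(-tb)\,db.$$
For large $|b|$ we have $f(w\mathbf n(b))=\pm\chi_E(b)|b|^{-s-1}f(1)$, so the limit stabilizes. We use four standard facts.

- **(W1)** If the restriction of $f_s\in I(s)$ to $\mathrm{SL}_2(O)$ is independent of $s$, then $W_t(f_s)$ is a polynomial in $p^{-s}$. This follows from the stabilization.
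- **(W2)** Suppose $\chi_B=\chi_E$ and $\phi\in\mathcal S(B)$. Then $f(g)=(r_B(g)\phi)(0)$ lies in $I(\dim B/2-1)$. By Fourier inversion, $W_t(f)=\gamma_B\int_{Q=t}\phi$, for the fibre measure $dx/dQ$.
- **(W3)** If $f\in I(0)$ and $W_t(f)=0$ for all $t\ne0$, then $f=0$. Indeed, the Fourier transform of $b\mapsto f(w\mathbf n(b))$ is supported at 0. So this function is constant, and it tends to 0 at infinity.
- **(W4)** There is a decomposition of representations $I(0)=I_+\oplus I_-$. The functional $W_t$ kills $I_-$ if $t\in Q(E)$, and kills $I_+$ otherwise. For split $E$, take $I_-=0$. For anisotropic $E$, the summands come from the two planes with character $\chi_E$ [KR].

**Definition.** A function on $\{u+e:u\in U,\ e\in E,\ Q(e)\ne0\}$ is *spherical* if it has the form
$$u+e\longmapsto W_{Q(e)}(\Psi)(u),\qquad \Psi\in\big(I(0)\otimes\mathcal S(U)\big)^{\mathrm{SL}_2(O)}.$$
We view $\Psi$ as an $\mathcal S(U)$-valued function. Invariance then means $\Psi(g\kappa)=r_U(\kappa)^{-1}\Psi(g)$ for $\kappa\in\mathrm{SL}_2(O)$. Spherical functions form a vector space.

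**Lemma 4.1.** *If $\phi\in\mathcal S(\mathbb V)$ is $\mathrm{SL}_2(O)$-invariant, then $x\mapsto\int_{\mathrm{SO}(E)}\phi(hx)\,dh$ is spherical.*

*Proof.* Put $\Psi(g)=(r_E(g)\phi)|_U$. It is invariant because $r_{\mathbb V}=r_U\otimes r_E$. By (W2), $W_t(\Psi)(u)$ is $\gamma_E$ times the integral of $\phi(u+\cdot)$ over the fibre $Q=t$ in $E$.

The group $\mathrm{SO}(E)$ acts simply transitively on each nonempty fibre with $t\neq0$. All the fibre measures give the same Haar measure. Indeed, two anisotropic vectors are related by a similitude commuting with $\mathrm{SO}(E)$, and it scales $de$ and $dt$ by the same factor. ∎

**Theorem 4.2.** *Let $\Delta$ be a function on the rank $n$ lattices in $\mathbb V$ that vanishes on non-integral lattices. Suppose that $x\mapsto\Delta(M+Ox)$ is spherical for every lattice $M$ of rank $n-1$. Then $\Delta=0$.*

*Proof.* Suppose not. Choose $L$ with $\Delta(L)\ne0$ and $\operatorname{val}\det L$ minimal. This is possible because such lattices are integral.

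*Step 1: constraints on $L^\vee$.* Let $\lambda\in L^\vee$ be primitive with $Q(\lambda)\ne0$. Put $M=L\cap\lambda^\perp$, $U=M_F$ and $E=U^\perp$. Choose $x_0\in L$ with $(x_0,\lambda)=1$, so that $L=M+Ox_0$.

The $E$-component of $x_0$ is $\lambda/(2Q(\lambda))$, which has norm $1/(4Q(\lambda))$. Let $v$ be the valuation of this norm. We have
$$\det(M+O(u+e))=2Q(e)\det M.$$
By minimality, $\Delta(M+O(u+e))=0$ whenever $\operatorname{val}Q(e)<v$.

Let $\Psi$ represent this spherical function. By (W4) we may project it to $I_+\otimes\mathcal S(U)$. The functions $g\mapsto\Psi(g)(u)$, for $u\in U$, span a subspace $\mathcal E\subset I_+$. It is $\mathrm{SL}_2(O)$-stable because $\Psi$ is invariant, and it is nonzero because $\Delta(L)\ne0$.

Every $f\in\mathcal E$ satisfies $W_t(f)=0$ for all $t$ with $\operatorname{val}t<v$. Hence, for $b\in p^{-v}O$ and all $t\ne0$,
$$W_t(\mathbf n(b)f-f)=(\psi(tb)-1)W_t(f)=0.$$
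By (W3), $\mathbf n(p^{-v}O)$ acts trivially on $\mathcal E$.

Suppose $v\ge0$. The conjugates of $\mathbf n(O)$ generate $\mathrm{SL}_2(O)$, so this group acts trivially on $\mathcal E$. In particular $\chi_E$ is unramified. If $v\ge1$, then $\mathcal E$ is also fixed by $\mathbf n(p^{-1})$, hence by $\mathrm{SL}_2(F)$. This is impossible, because $I(0)$ contains no nonzero constant function. We have proved:

- **(i)** The lattice $2L^\vee$ is integral.
- **(ii)** If $\lambda\in L^\vee$ and $Q(2\lambda)$ is a unit, then the character of the plane $F\lambda\perp L_F^\perp$ is unramified.

In (ii), $\lambda$ is automatically primitive by (i).

*Step 2: $p$ odd.* By (i), $L$ is self-dual. So it embeds in $H$, which is impossible for a rank $n$ lattice in $\mathbb V$.

*Step 3: $p=2$.* For a unit $d$, the Hilbert symbol character $(\cdot,d)$ is unramified if and only if $d\equiv1\pmod4$. So (ii) implies that all units represented by $2L^\vee$ are congruent modulo 4.

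Write $L$ as an orthogonal sum of lines with form $cx^2$ and planes with form $2^aQ_0$, where $Q_0$ is self-dual and $a\ge0$. The corresponding summands of $2L^\vee$ have forms $c^{-1}x^2$ and $2^{2-a}Q_0$. By (i), each $c$ is a unit and each $a$ is at most 2. Since $n$ is odd, the number of lines is odd. In particular, some line in $2L^\vee$ represents a unit $u_1$.

A self-dual plane represents every unit. The congruence condition therefore excludes the following cases.

- If some $a=2$, then $2L^\vee$ represents all units.
- If some $a=1$, then it represents $u_1$ and $u_1+2$.
- If there are at least three lines, it represents units $u_1,u_2,u_3$ and $u_1+u_2+u_3$. These cannot all be congruent modulo 4.

Hence $L=L_0\perp\langle c\rangle$, with $L_0$ self-dual of rank $m-2$ and $c$ a unit. Self-dual lattices are classified by their rank and the Arf invariant of their reduction. So $H$ is the sum of $L_0$ and a self-dual plane. That plane represents $c$. Thus $L$ embeds in $H$, again a contradiction. ∎

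## 5. Differences of densities

**Proposition 5.1.** *If $M\subset U$ is not horizontal, then $\partial\mathrm{Den}^\circ_M$ is spherical.*

*Proof.* We first derive a formula valid for every integral lattice $M$ of $U$. Define $\Psi_{M,s}\in(I(s)\otimes\mathcal S(U))^{\mathrm{SL}_2(O)}$ by
$$\Psi_{M,s}(\mathbf n(b)\mathbf m(a)\kappa)=\chi_E(a)|a|^{s+1}\,r_U(\kappa)^{-1}1_M.$$
This is well defined because $M$ is integral and $\chi_U=\chi_E$ on units.

Fix $j\ge0$ and consider the isometric embeddings $\iota:U\to H_j\otimes F$. A basis of $M$ identifies them with a fibre of the Gram map on $(H_j\otimes F)^{n-1}$. Let $d_M\iota$ be the fibre measure. Then $\alpha(p^{-j},M)$ is the volume of $\{\iota:\iota(M)\subset H_j\}$.

A change of basis $g$ scales the measure on tuples by $|\det g|^{m+2j}$ and the measure on Gram matrices by $|\det g|^{n}$. Thus, for $M'\supset M$,
$$d_M\iota=[M':M]^{-1-2j}\,d_{M'}\iota.$$
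Let $\beta_j(M)$ be the $d_M\iota$-volume of $\{\iota:\iota^{-1}(H_j)=M\}$. Then
$$\alpha(p^{-j},M)=\sum_{M'\supset M}[M':M]^{-1-2j}\beta_j(M').$$
By induction on overlattices, $\beta_j(M)=\beta(p^{-j},M)$ for a polynomial $\beta(X,M)$. By definition, $\beta(1,M)=0$ unless $M$ is horizontal.

Now let $x=u+e$ with $t=Q(e)\ne0$. Put $E_\iota=\iota(U)^\perp$. This space has dimension $2+2j$, character $\chi_E$ and Weil index $\gamma_U^{-1}$. Integrating first over the image of $x$ gives
$$\alpha(p^{-j},M+Ox)=|\det M|^{-1/2}\int_{\iota(M)\subset H_j}\Big(\int_{e'\in E_\iota,\ Q(e')=t}1_{H_j}(\iota u+e')\Big)\,d_M\iota.\tag{2}$$
The factor $|\det M|^{-1/2}=\operatorname{vol}(M^\vee)$ is the Jacobian from using the pairings with a basis of $M$ as coordinates on $U$.

By (W2), the inner integral equals $\gamma_UW_t(f)$, where
$$f(g)=(r_{E_\iota}(g)1_{H_j})(\iota u)\in I(j).$$
The invariance of $1_{H_j}$ gives $r_{E_\iota}(\kappa)1_{H_j}=r_U(\kappa)^{-1}1_{H_j}$ for $\kappa\in\mathrm{SL}_2(O)$. Restricting to $\iota(U)$, we find
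$$f(g)=\Psi_{M',j}(g)(u),\qquad M'=\iota^{-1}(H_j).$$
So the inner integral depends on $\iota$ only through $M'$.

With $X=p^{-s}$, put
$$a(X,M,x)=\gamma_U|\det M|^{-1/2}\,\beta(X,M)\,W_t(\Psi_{M,s})(u).$$
This is a polynomial by (W1). Since $|\det M|^{-1/2}=[M':M]\,|\det M'|^{-1/2}$, equation (2) for all $j\geq0$ gives
$$\alpha(X,M+Ox)=\sum_{M'\supset M}X^{2\operatorname{length}(M'/M)}\,a(X,M',x).$$

The left side vanishes at $X=1$ for every $M$. By induction, $a(1,M,x)=0$ for every $M$. Differentiating and comparing with (1) gives
$$\partial\mathrm{Den}^\circ_M(x)=-a'(1,M,x)/c(H).$$
If $M$ is not horizontal, then $\beta(1,M)=0$, and therefore
$$\partial\mathrm{Den}^\circ_M(u+e)=-\frac{\gamma_U|\det M|^{-1/2}\beta'(1,M)}{c(H)}\,W_{Q(e)}(\Psi_{M,0})(u).$$
This function is spherical. For non-integral $M$ the difference is zero. ∎

## 6. Differences of cycles

Let $C\subset\mathrm{RZ}$ be an integral proper curve over $k$. Put $\phi_C(x)=\deg\mathcal O(\mathcal Z(x))|_C$ for $x\ne0$, and $\phi_C(0)=-\deg\omega|_C$.

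**Proposition 6.1.** *The function $\phi_C$ is an $\mathrm{SL}_2(O)$-invariant Schwartz function on $\mathbb V$.*

*Proof.* The set $\Lambda_C=\{x:C\subset\mathcal Z(x)\}$ is an integral $O$-module. It spans $\mathbb V$ because $C$ is quasi-compact, so it is a lattice.

By Lemma 3.2(2), $\phi_C=-\deg\omega|_C$ on $\Lambda_C$. For $x\notin\Lambda_C$, $\phi_C(x)$ is the length of $C\cap\mathcal Z(x)$, which depends only on $x+\Lambda_C$. If this intersection is nonempty, then $\Lambda_C+Ox$ is integral. Thus $\phi_C$ is locally constant and supported in $\{x\in\Lambda_C^\vee:Q(x)\in O\}$. In particular it is a Schwartz function fixed by $\mathbf n(O)$.

For $\phi\in\mathcal S(V'(\mathbb A_f))$, put $\theta(\tau,\phi)=\sum_{x\in V'}\phi(x)q^{Q(x)}$. By (F4), $g_C(\tau,\phi^p)=\theta(\tau,\phi_C\otimes\phi^p)$ for every $\phi^p$, once $K^p$ is small enough. Poisson summation on the positive definite space $V'$ gives
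$$\theta(-1/\tau,\phi)=(\tau/i)^{m/2}\theta(\tau,\hat\phi).$$
Comparing with the opposite sign in (F5), we obtain
$$\theta\big(\tau,(\hat\phi_C+\phi_C)\otimes\phi^p\big)=0\qquad\text{for all }\phi^p.$$

Fix $x\in V'$. Only finitely many vectors of $V'$ of norm $Q(x)$ lie in a given compact subset of $V'(\mathbb A_f)$. Take $\phi^p$ to be the characteristic function of a sufficiently small neighbourhood of $x$. The coefficient of $q^{Q(x)}$ is then $(\hat\phi_C+\phi_C)(x)$.

By density, $\hat\phi_C=-\phi_C$. Since $\gamma_{\mathbb V}=-1$, the element $w$ fixes $\phi_C$. Finally, $w$ and $\mathbf n(O)$ generate $\mathrm{SL}_2(O)$. ∎

**Proposition 6.2.** *If $M\subset U$ is not horizontal, then $\mathrm{Int}^\circ_M$ is spherical.*

*Proof.* A *horizontal curve* is a closed formal subscheme $\xi=\operatorname{Spf}R\subset\mathcal N$, where $R$ is a domain finite and flat over $\breve O$. For any lattice $M$ of $U$, put
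$$h_M(x)=\tfrac12\sum_{\xi\subset\mathcal Z(M)}\operatorname{length}\big(\xi\cap\mathcal Z(x)\big).$$
We show that this sum is finite and that $\mathrm{Int}_M-h_M$ is spherical for every $M$. We then show that $h^\circ_M=0$ unless $M$ is horizontal. Taking differences gives the proposition.

After translating by $\mathrm{SO}(\mathbb V)$, we may use Construction 3.1 for $M$. Let $U'$ be the rational span of the chosen basis, and let $E'=U'^\perp\subset V'$. Suppose $\mathcal N'$ consists of $d$ copies of $\mathcal N$.

*Step 1: decomposition.* The scheme $\mathcal M$ has dimension $n$. Derived intersection with a Cartier divisor lowers the dimension filtration on the Grothendieck group of coherent sheaves by one. So in the Grothendieck group of $Y$,
$$[\mathcal O_{D_1}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{D_{n-1}}]=\sum_Zm_Z[\mathcal O_Z].$$
The sum is finite. Each $Z$ is a closed point of $Y_k$, an integral curve in $Y_k$, or the closure of a point of the generic fibre.

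For a coherent sheaf $\mathcal F$ on $Y$, let $\tilde{\mathcal F}$ be the part of $\Theta^*\mathcal F$ on the open and closed piece $\mathcal Z(M)$ of $\Theta^{-1}(Y)\subset\mathcal N'$. Put
$$\langle\mathcal F,x\rangle=\chi(\mathcal N',\tilde{\mathcal F}\otimes^{\mathbb L}\mathcal O_{\mathcal Z(x)}).$$
This is finite by Lemma 3.2(1). It is additive in $\mathcal F$ because $\Theta$ is flat. Hence
$$2d\,\mathrm{Int}_M(x)=\sum_Zm_Z\langle\mathcal O_Z,x\rangle.$$

Closed points contribute zero. By (F3), the $D_i$ meet transversally in the generic fibre, so the closure of each point of that fibre has $m_Z=1$. Such a closure either misses the special fibre or is finite over the henselian ring $\breve O$. Since $\Theta$ is an isomorphism on completed local rings, these terms add up to $2d\,h_M(x)$. In particular $h_M(x)$ is finite.

*Step 2: the vertical curves that contribute are supersingular.* Let $Z\subset Y_k$ be an integral curve with $\tilde{\mathcal O}_Z\ne0$. It contains a supersingular point.

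The algebra $\operatorname{End}^0(A_Z)$ contains $B=C(U')\otimes C(V)^{\rm op}$, which is central simple of degree $2^{m-1}=\dim A$. The grading involution $\epsilon$ normalizes $B$ but does not lie in $B$. To see this, let $\delta$ be the Clifford product of an orthogonal basis of $U'$, and take an anisotropic $e\in V_\ell$ orthogonal to $U'$. On the Tate module, left multiplication by $\delta e$ commutes with $B$ and anticommutes with $\epsilon$.

By Skolem–Noether, $B$ and $\epsilon$ generate the tensor product of $B$ with a quadratic étale algebra. So $\operatorname{End}^0(A_Z)$ contains an étale algebra of degree $2\dim A$. By Grothendieck's theorem [Oo], an abelian variety in characteristic $p$ with this property is geometrically isogenous to one defined over a finite field. Apply this at the generic point of $Z$. All geometric fibres over $Z$ are then isogenous, hence supersingular.

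*Step 3: their contribution is spherical.* By Step 2 and connectedness, $Z$ lies in $\Gamma\backslash\mathcal Z(M)$.

The group $\mathrm{GSpin}(E')$ is the multiplicative group of an imaginary quadratic field, and $\Gamma$ has finite index in the group of $p$-units of that field. Thus the image $\bar\Gamma$ of $\Gamma$ in $\mathrm{SO}(E)$ is discrete and cocompact.

The inverse image of $Z$ in $\mathcal Z(M)\subset\mathcal N'$ is an étale $\bar\Gamma$-torsor. Its irreducible components are the translates of one proper curve $C$, which has finite stabilizer. Its structure sheaf differs from the sum of those of its components by a sheaf with discrete support. Therefore
$$\langle\mathcal O_Z,x\rangle=\frac1{|\mathrm{Stab}_{\bar\Gamma}(C)|}\sum_{\gamma\in\bar\Gamma}\phi_C(\gamma x).$$

By Proposition 6.1, we obtain
$$(\mathrm{Int}_M-h_M)(x)=\sum_{\gamma\in\bar\Gamma}\phi(\gamma x)$$
for an $\mathrm{SL}_2(O)$-invariant $\phi\in\mathcal S(\mathbb V)$. The left side is $\mathrm{SO}(E)$-invariant, because $\mathrm{GSpin}(E)\subset J$ preserves $\mathcal Z(M)$. Average over the compact group $\mathrm{SO}(E)/\bar\Gamma$. Lemma 4.1 then shows that $\mathrm{Int}_M-h_M$ is spherical.

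*Step 4: the horizontal differences.* For a horizontal curve $\xi\subset\mathcal Z(M)$, put $M(\xi)=\{u\in U:\xi\subset\mathcal Z(u)\}$. By (1), $h^\circ_M$ is the part of $h_M$ coming from the curves with $M(\xi)=M$.

Consider $A$ over the normalization of $R$, a complete discrete valuation ring of characteristic zero. The realization on $T_pA\cong C(H)$ gives an isometric embedding $U\to H_F$. By Tate's full faithfulness theorem, $u\in U$ is an endomorphism of $A[p^\infty]$ exactly when it preserves $T_pA$. This holds exactly when its image lies in $H$.

So $M(\xi)$ is identified with $U\cap H$, a direct summand of $H$. Hence $h_M^\circ=0$ unless $M$ is horizontal. ∎

## 7. Proof of Theorem A

Put $\Delta=\mathrm{Int}-\partial\mathrm{Den}$. It vanishes on non-integral lattices. For $M$ of rank $n-1$, put $\Delta_M(x)=\Delta(M+Ox)$.

If $M$ is horizontal, then $\Delta^\circ_M=0$ by Proposition 3.4. Otherwise $\Delta_M^\circ$ is spherical by Propositions 5.1 and 6.2. By (1), every $\Delta_M$ is spherical. Theorem 4.2 gives $\Delta=0$.

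This proves the theorem for self-dual $H$ of even rank at least 6. The remaining cases follow from Lemma 3.3, as explained in §3. ∎

## 8. Proof of Theorem B

Take $V=\Lambda_{\mathbb Q}$ and fix $p$. As in Lemma 3.2(1), $Z(T)_p$ is supported in the supersingular locus.

Suppose first that $V'$ represents $T$. Choose $\mathbf x\in V'^n$ with moment matrix $T$, and let $L$ be its $O$-span. The group $\mathrm{GSpin}(V')(\mathbb Q)$ acts transitively on such tuples, with stabilizer $\mathbb Q^\times=p^{\mathbb Z}\times\mathbb Z_{(p)}^\times$.

Give $\mathbb Z_\ell^\times$, $\mathrm{GSpin}(\Lambda_\ell)$ and $\mathrm{SO}(\Lambda_\ell)$ volume one. By (F4), the Euler characteristic at $p$ equals
$$2\,\mathrm{Int}(L)\cdot\operatorname{vol}\big(\mathbb Z_{(p)}^\times\backslash\mathbb A_f^{p,\times}\big)\cdot\prod_{\ell\ne p}\int_{\mathrm{SO}(V_\ell)}1_{\Lambda_\ell^n}(h^{-1}\mathbf x)\,dh.$$
The volume in this formula is $1/2$.

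The integral at $\ell$ equals $\alpha_\ell(1,T)/c(\Lambda_\ell)$. Indeed, the tuples with moment matrix $T$ form an $\mathrm{SO}(V_\ell)$-torsor. Because $m=n+1$, the differential form defining the fibre measure is $\mathrm{GL}_n$-invariant. All nonsingular matrices are equivalent over $\overline{\mathbb Q}_\ell$, so the resulting Haar measure does not depend on $T$. Evaluating it on a hyperspecial sublattice of rank $n$ shows that it gives $\mathrm{SO}(\Lambda_\ell)$ volume $c(\Lambda_\ell)$. (Compare [KRY, §5.3].)

By Theorem A, the contribution of $p$ to $\widehat{\deg}\,Z(T)$ is therefore
$$\Big(\prod_\ell c(\Lambda_\ell)^{-1}\Big)\cdot\big(-\alpha_p'(1,T)\log p\big)\prod_{\ell\ne p}\alpha_\ell(1,T).\tag{3}$$

Suppose instead that $V'$ does not represent $T$. Then $Z(T)_p$ is empty. By Hasse–Minkowski and the product formula for Hasse invariants, some $V_\ell$ with $\ell\ne p$ does not represent $T$. So (3) is zero too.

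Now sum (3) over $p$. The lattices $\Lambda_\ell$ are split, so
$$\prod_\ell c(\Lambda_\ell)^{-1}=\zeta(m/2)\prod_{i=1}^{m/2-1}\zeta(2i).$$
The Euler product $\prod_p\alpha_p(p^{-s},T)$ converges absolutely near $s=0$. The product rule gives the first formula of Theorem B.

For the second, recall the classical factorization [Ku]
$$E_T(\tau,s)=W_{T,\infty}(\tau,s)\prod_p\alpha_p(p^{-s},T).$$
In weight $(n+1)/2$, the value $W_{T,\infty}(\tau,0)$ is $q^T$ times a nonzero constant depending only on $n$. The Euler product vanishes at $s=0$, because by the product formula some $V_p$ does not represent $T$. Differentiating at $s=0$ completes the proof. ∎
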